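# Power-law fluctuations and coalescence of geodesics in first-passage percolation in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that passage times in first-passage percolation on $\mathbb Z^d$ fluctuate at least like a positive power of the distance, in every dimension and every direction. The weights are i.i.d. with an almost everywhere continuous density, and nothing is assumed about the limit shape. For $d\ge3$ it was not known that the variance diverges. We also prove that geodesics from nearby points coalesce, with a power-law tail. For weights with finite mean, this solves the Benjamini–Kalai–Schramm midpoint problem and the density form of the highways and byways problem in all dimensions. The fluctuation and coalescence theorems hold on every graph of polynomial growth.

## 1. Introduction

LaGatta and Wehr [LW] studied minimizing geodesics of a random Riemannian metric on $\mathbb R^d$. They conjectured that such a metric, like lattice first-passage percolation, fluctuates on a scale $n^{\chi}$ at distance $n$, with a universal Kardar–Parisi–Zhang exponent $\chi=\chi(d)$. The most basic question about this picture is whether $\chi$ is positive. For $d\ge 3$ this has been open even in the lattice model, and physicists have long debated whether $\chi$ vanishes above an upper critical dimension (see [ADH]). We show that in the lattice model it never does.

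### Setting

Let $G$ be a connected simple graph, with graph distance $\operatorname{dist}$ and balls $B(v,r)$. Assume that for some $C_0$ and $D\ge1$,
$$|B(v,r)|\le C_0r^D\qquad\text{for all vertices } v\text{ and all } r\ge1 .$$
The main example is $\mathbb Z^d$, with $D=d$. All degrees are at most $\Delta:=\max(C_0,3)$.

The edges carry i.i.d. nonnegative weights $t_e$ whose law has **a density that is continuous Lebesgue-almost everywhere**. Exponential, uniform, Gamma, lognormal and Pareto weights are examples. The weight $t(\eta)$ of a path $\eta$ is the sum of its edge weights, and $T(u,v)$ is the infimum of the weights of paths from $u$ to $v$.

Choose $\lambda$ with $\Delta\,\mathbb Ee^{-\lambda t_e}\le e^{-1}$. A union bound gives
$$\mathbb P(\text{some self-avoiding path from $x$ with $m$ edges has weight}\le h)\le e^{\lambda h-m}.\tag{1}$$
Hence the infimum defining $T(u,v)$ is almost surely attained. The minimizer is unique because the weights have a density. We call it the geodesic $\gamma(u,v)$.

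Two geodesics ending at $v$ coincide after their first common vertex. So the edge set $\gamma(u,v)\setminus\gamma(u',v)$ is an initial segment of $\gamma(u,v)$.

### Results

Throughout,
$$\alpha=\frac1{4000\,D},$$
and the constants $c,C>0$ depend only on $C_0$, $D$ and the weight law.

**Theorem 1 (fluctuations).** *For all $u\ne v$, $a\in\mathbb R$ and $h\ge0$,*
$$\mathbb P\big(a\le T(u,v)\le a+h\big)\le C(1+h)\operatorname{dist}(u,v)^{-\alpha}.$$
*In particular, $\operatorname{Var}T(u,v)\ge c\operatorname{dist}(u,v)^{2\alpha}$ whenever $\operatorname{dist}(u,v)\ge C$.*

The same bound holds for directed first- and last-passage percolation on $\mathbb Z^d$ with edge weights (Remark 9).

**Theorem 2 (coalescence).** *For all vertices $u,u',v$, all $r\ge1$ and all $h\ge0$,*
$$\mathbb P\big(|\gamma(u,v)\setminus\gamma(u',v)|>r\big)\le C(1+h)r^{-\alpha}+\mathbb P\big(T(u,u')>h\big).$$

The bound is uniform in the target $v$.

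**Theorem 3 (midpoints and highways).** *Let $G=\mathbb Z^d$ with $d\ge2$, and assume $\mathbb Et_e<\infty$. Let $r\ge1$.*

*(a) If $z$ is at distance at least $r$ from both $u$ and $v$, then $\mathbb P(z\in\gamma(u,v))\le Cr^{-\alpha/4}$.*

*(b) Let $\mathcal H$ be the set of vertices that lie on some infinite geodesic starting at $0$. Then $\mathbb E|\mathcal H\cap B(0,r)|\le Cr^{d-\alpha/4}$.*

### Previous results

*Fluctuations in the plane.* Newman and Piza [NP] proved $\operatorname{Var}T(0,x)\ge c\log|x|$, and Pemantle and Peres [PP] treated exponential weights. Fluctuations of order at least $\sqrt{\log|x|}$ were established for general laws in [C, DHHX, BC]. Elboim [E] proved $\mathbb P(T(0,x)\in[a,a+1])\le C/\sqrt{\log|x|}$. Newman and Piza also obtained $\chi\ge1/8$, but only in directions in which the limit shape is curved. For an arbitrary direction, the best bound was logarithmic.

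*Fluctuations for $d\ge3$.* The best lower bound on the variance was a constant [K]. The inequality $\chi\ge(1-(d-1)\xi)/2$ of Wehr and Aizenman [WA], where $\xi$ is the wandering exponent, says nothing when $d\ge3$ and $\xi\ge1/2$. Nakajima [N] proved divergence of a different quantity, the largest deviation of the growing ball from a deterministic shape. The recent power-law estimates for isotropic Riemannian models in [BSS, AB] improve the upper bound on fluctuations.

*Geodesics.* The midpoint problem was posed in [BKS], and the highways and byways problem in [HW]. In the plane, the first was solved in [DH] under a differentiability assumption and in [AH] without it. The second was solved in the plane in [AHH]. Dembin, Elboim and Peled [DEP1] proved planar coalescence and midpoint estimates with power rates, under an assumption on the limit shape, and a power rate for the highways problem. The absence of planar bigeodesics was recently announced in [O].

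All of these proofs use planarity. For $d\ge3$ the midpoint problem remained open (see [DEP2]). Alexander [A] obtained results on coalescence and bigeodesics in general dimension under unproven hypotheses, which include $\chi>0$.

*Scope.* We have not optimized $\alpha$. Some regularity of the law is necessary, since a large atom at the bottom of its support gives bounded fluctuations in some directions [Z]. Our proof uses the fact that the weight of a path is a sum of independent variables. It does not cover the smooth metrics of [LW], and it does not exclude bigeodesics for $d\ge3$.

### Idea of the proof

Fix a path and all the weights off it. The path is a geodesic exactly when the weight of each of its segments is below a threshold set by the environment. This describes a convex polytope. The logarithmic derivative of its volume with respect to the total weight measures the inverse of the fluctuation scale.

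We bound the $q$-th power of this derivative for a segment by the same quantities for its three thirds, gaining a factor $e^{-\sqrt q/16}$. The price is that, for each third, we discard the constraints on segments containing it.

After about $\log N$ steps, for a path of length $N$, the remaining constraints still force the path to consist of two geodesics joined by a short piece. By polynomial growth there are only polynomially many such paths. For large $q$, the accumulated gain beats their number.

## 2. An inequality for interval constraints

We use two classical facts.

* **Brunn–Minkowski.** The volume of the sections of a convex body by parallel hyperplanes is a log-concave function of the height. So is the volume below the hyperplane.
* **The Holley–Preston theorem** ([P]; see also [KR]). Suppose that probability densities $\phi,\phi'$ on $\mathbb R^n$ satisfy $\phi(U\wedge U')\,\phi'(U\vee U')\ge\phi(U)\,\phi'(U')$ for all $U,U'$. Then $\phi$ is stochastically dominated by $\phi'$ in the coordinatewise order.

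Fix $q\ge1024$. Let $w_1,\dots,w_N$ be independent, with $w_i$ uniform on $[0,\ell_i]$ for some $\ell_i>0$. An *interval* is a nonempty set of consecutive integers in $[N]=\{1,\dots,N\}$. Write $w(J)=\sum_{i\in J}w_i$.

A *wall system* assigns a number $c(J)\in\mathbb R\cup\{+\infty\}$ to each interval $J$. We say that *the wall $J$ holds* if $w(J)\le c(J)$.

For an interval $I$ with $|I|\ge2$, let $K_I$ be the event that every wall $J$ with $J\not\supseteq I$ holds. Define
$$F_I(x)=\mathbb P\big(K_I,\ w(I)\le x\ \big|\ w_i,\ i\notin I\big),\qquad Z_I=F_I'.$$

Given the coordinates outside $I$, the event $K_I$ is a polytope in $\mathbb R^I$. If it has zero volume, then $F_I\equiv0$. Otherwise $F_I$ and $Z_I$ are log-concave, and $Z_I$ is piecewise polynomial with compact support. Moreover $Z_I$ is continuous on all of $\mathbb R$. Indeed, each defining inequality involves a proper subinterval of $I$, so no facet is parallel to the hyperplanes $\{w(I)=x\}$.

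The central quantity is
$$W(I)=\mathbb E\,\Lambda(F_I),\qquad\text{where}\qquad \Lambda(F)=\sup_{x:\,F(x)>0}\frac{F'(x)^q}{F(x)^{q-1}},\quad\Lambda(0)=0 .$$

**Lemma 4.** *Let $F=F_I$ and $Z=Z_I$. For $x\in\mathbb R$, $g\ge0$ and $S>0$,*
$$F(x+g)^{1/q}\le F(x)^{1/q}+\frac gq\,\Lambda(F)^{1/q},\tag{2}$$
$$\int_{\mathbb R}(Z'-SZ)_+\le\frac{S^{1-q}}q\,\Lambda(F).\tag{3}$$

*Proof.* The function $F^{1/q}$ is continuous, and where $F>0$ its derivative is at most $\Lambda(F)^{1/q}/q$. This gives (2).

The ratio $Z'/Z$ is nonincreasing on the interior of the support of $Z$. So the integral in (3), if nonzero, equals $Z(x)-SF(x)$ for some $x$ with $F(x)>0$. Put $y=Z(x)/(SF(x))$. Since $y-1\le y^q/q$,
$$Z(x)-SF(x)=SF(x)(y-1)\le\frac{S^{1-q}}q\,\frac{Z(x)^q}{F(x)^{q-1}}.\qquad\square$$

**Lemma 5.** $W(I)\le|I|^q\,\mathbb E\big[\mathbf 1_{K_I}\,w(I)^{-q}\big]$.

*Proof.* Multiplication by $\theta\in(0,1)$ maps the polytope in $\mathbb R^I$ into itself. Hence $F_I(\theta x)\ge\theta^{|I|}F_I(x)$, and so $F_I'(x)\le|I|F_I(x)/x$ for $x>0$. Therefore, when $F_I(x)>0$,
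$$\frac{F_I'(x)^q}{F_I(x)^{q-1}}\le|I|^q\,\frac{F_I(x)}{x^q}\le|I|^q\,\mathbb E\big[\mathbf 1_{K_I}w(I)^{-q}\mid w_i,\ i\notin I\big].$$
Take the supremum over $x$, then the expectation. $\square$

The next inequality is the main step of the paper.

**Proposition 6.** *Let $I$ be the disjoint union of consecutive intervals $I_1,I_2,I_3$, each with at least two elements. For every wall system,*
$$W(I)\le e^{-\sqrt q/16}\,\big(W(I_1)+W(I_2)+W(I_3)\big).$$

*Proof.* Condition on the coordinates outside $I$. If a wall disjoint from $I$ fails, all four conditional quantities vanish. Otherwise, each wall $J$ meeting $I$ becomes a wall on $J\cap I$, and for each subinterval of $I$ we keep the smallest resulting bound. The interval $J$ contains $I$, or $I_j$, exactly when $J\cap I$ does. So it suffices to treat the case $I=[N]$, in which $F:=F_I$ is deterministic.

Fix $b$ with $m:=F(b)>0$, and put $s=F'(b)/m$. We may assume that the $W(I_j)$ are finite. Let $S>0$ be any number such that
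$$W(I_j)\le mS^q\qquad(j=1,2,3).$$
We will prove
$$s\le\Big(1-\frac1{16\sqrt q}\Big)S.\tag{4}$$
Taking the infimum over $S$ then gives $ms^q\le e^{-\sqrt q/16}\max_jW(I_j)$. The supremum of $ms^q$ over $b$ is $W(I)$, so the proposition follows.

The value $c(I)$ plays no role in the four quantities, so we reset it to $c(I)=b$. Let $A$ be the event that all walls hold. Then $\mathbb P(A)=m$. For $j=1,2,3$,
$$A=K_{I_j}\cap\{w(I_j)\le b_j\},\qquad b_j:=\min_{J\supseteq I_j}\big(c(J)-w(J\setminus I_j)\big),$$
and $b_j$ depends only on the coordinates outside $I_j$.

Call a wall *long* if it meets both $I_1$ and $I_3$, and *short* otherwise. For $g\ge0$, let $A_g$ be the event that all short walls hold and that $w(J)\le c(J)+g$ for all long $J$. We bound $\mathbb P(A_g)$ from above using $I_2$, and from below using $I_1$ and $I_3$.

**Step 1: the upper bound.** Every long wall contains $I_2$. Hence $\mathbb P(A_g)\le\mathbb EF_{I_2}(b_2+g)$, while $\mathbb EF_{I_2}(b_2)=m$. By (2) and Minkowski's inequality in $L^q$,
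$$\mathbb P(A_g)\le\Big(m^{1/q}+\frac gq\,W(I_2)^{1/q}\Big)^q\le m\Big(1+\frac{Sg}q\Big)^q.\tag{5}$$

**Step 2: moving weight from $I_3$ to $I_1$.** Write $X=w(I_1)$, $Y=w(I_3)$ and $z=(w_i)_{i\in I_2}$. Let $|z|$ be the sum of the coordinates of $z$. Let $p_g(x,y,z)$ be the Lebesgue density of $(X,Y,z)$ on the event $A_g$, so that $\int p_g=\mathbb P(A_g)$. Put
$$p=p_0,\qquad\tilde p(x,y,z)=p(x+g,\,y-g,\,z).$$
We claim that
$$\|\tilde p-p\|_{L^1}\le2gm\Big(S-s+\frac{2S}q\Big).\tag{6}$$

Consider the compactly supported distribution $\sigma_1=\partial_xp-Sp$. Given the coordinates outside $I_1$, the variable $X$ has density $Z_{I_1}(x)\mathbf 1_{x\le b_1}$ on $A$. Integration by parts gives, for smooth $\varphi$,
$$\sigma_1(\varphi)=\mathbb E\Big[\int_{-\infty}^{b_1}\varphi(x,Y,z)\,(Z_{I_1}'-SZ_{I_1})(x)\,dx-\varphi(b_1,Y,z)\,Z_{I_1}(b_1)\Big].$$
The function $Z_{I_1}$ is unimodal and bounded by $1/\ell_1$, so $\sigma_1$ is a finite signed measure. The boundary term is a negative measure. By (3), the positive part $\sigma_1^+$ therefore has mass at most
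$$S^{1-q}W(I_1)/q\le mS/q.$$

Let $H$ be the open half-space $\{x+y+|z|<b\}$. Take $\varphi=\theta(x+y+|z|)$, where $\theta$ is smooth and decreases from $1$ to $0$ on $[b-2\varepsilon,b-\varepsilon]$. On $A$, the total $w(I)$ has density $F'\mathbf 1_{(-\infty,b]}$. By the definition of $\sigma_1$,
$$\sigma_1(\varphi)=-\int_{-\infty}^b(\theta'+S\theta)\,F'.$$
Let $\varepsilon\to0$. Since $F'$ is continuous, we get $\sigma_1(H)=F'(b)-SF(b)=m(s-S)$. Consequently,
$$|\sigma_1|(H)=2\sigma_1^+(H)-\sigma_1(H)\le m\Big(S-s+\frac{2S}q\Big).$$

The same bound holds for $\sigma_3=\partial_yp-Sp$, and $(\partial_x-\partial_y)p=\sigma_1-\sigma_3$. The half-space $H$ is invariant under translation in the direction $(1,-1,0)$. So for $\varphi\in C_c^\infty(H)$ with $|\varphi|\le1$,
$$\int\varphi\,(\tilde p-p)=\int_0^g(\sigma_1-\sigma_3)\big(\varphi(\,\cdot-(t,-t,0))\big)\,dt\le g\,\big(|\sigma_1|+|\sigma_3|\big)(H).$$
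Both $p$ and $\tilde p$ vanish almost everywhere off $H$. This proves (6).

**Step 3: gluing.** We claim that
$$\Big(\int\sqrt{p\,\tilde p}\Big)^2\le\mathbb P(A_g)\cdot me^{-sg}.\tag{7}$$

Fix $z$ and suppress it from the notation. Every short wall lies in $I_1\cup I_2$ or in $I_2\cup I_3$. So the short walls and the bounds $0\le w_i\le\ell_i$ define a product $P\times Q$ of polytopes $P\subset\mathbb R^{I_1}$ and $Q\subset\mathbb R^{I_3}$. We may assume that both have positive volume.

Let $\mu_x$ be the uniform probability measure on the section $P\cap\{X=x\}$, and let $\nu_y$ be that on $Q\cap\{Y=y\}$. Then
$$p_g(x,y)=f_1(x)\,f_3(y)\,\pi_g(x,y).$$
Here $f_1$ and $f_3$ are proportional to the volumes of these sections, and $\pi_g(x,y)$ is the $\mu_x\otimes\nu_y$-probability that $w(J)\le c(J)+g$ for all long $J$.

We need the following monotonicity.

> If $x<x'$ and $f_1(x),f_1(x')>0$, then the vector of prefix sums of $(w_i)_{i\in I_1}$ is stochastically larger under $\mu_{x'}$ than under $\mu_x$. The same holds for the vector of suffix sums.

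To see this, let $n=|I_1|$ and use the coordinates $U_i=w_1+\dots+w_i$, with $U_0=0$. In these coordinates $P$ is defined by inequalities of the form $U_j-U_i\le\text{const}$. It is therefore closed under coordinatewise minimum and maximum. If $U$ lies in the section $U_n=x$ and $U'$ in the section $U_n=x'$, then $U\wedge U'$ lies in the first section and $U\vee U'$ in the second. The two densities of $(U_1,\dots,U_{n-1})$ are normalized indicator functions, so they satisfy the Holley–Preston condition. Reversing the order of $I_1$ gives the statement for suffix sums.

A long wall involves the coordinates in $I_1$ only through a suffix sum. Monotonicity of the suffix sums gives
$$\pi_0(x+g,\,y-g)\le\pi_0(x,\,y-g).$$
A suffix sum also equals $X$ minus a prefix sum. When $X$ and the bounds of the long walls both increase by $g$, the conditions on the prefix sums are unchanged, and they are lower bounds. So monotonicity of the prefix sums gives
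$$\pi_0(x,y)\le\pi_g(x+g,\,y).$$

Both inequalities hold whenever $f_1(x)$, $f_1(x+g)$, $f_3(y)$ and $f_3(y-g)$ are positive. Also, $p(x,y)>0$ forces $x+y+|z|\le b$. Multiplying, we obtain for all $x,y$
$$p(x,y)\,p(x+g,y-g)\le p_g(x+g,y)\cdot p(x,y-g)\,\mathbf 1_{x+y+|z|\le b}.$$

Take square roots, integrate over $(x,y,z)$, and apply the Cauchy–Schwarz inequality. The first factor on the right integrates to $\mathbb P(A_g)$. The second integrates to $F(b-g)$, which is at most $me^{-sg}$ because $F$ is log-concave. This proves (7).

**Step 4: conclusion.** Suppose that (4) fails, and take $g=4\sqrt q/S$. Then
$$(S-s)g<\tfrac14,\qquad 2Sg/q=8/\sqrt q\le\tfrac14.$$
By (6), $\|\tilde p-p\|_{L^1}\le m$. Hence $\int\sqrt{p\tilde p}\ge\int\min(p,\tilde p)\ge m/2$, and (7) gives
$$\mathbb P(A_g)\ge\tfrac14\,m\,e^{sg}\ge\tfrac14\,m\,e^{Sg-1/4}.$$
On the other hand, $\log(1+a)\le a-a^2/4$ for $0\le a\le1$. With $a=Sg/q=4/\sqrt q$, the bound (5) gives
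$$\mathbb P(A_g)\le m\,e^{Sg-4}.$$
This is a contradiction, since $e^{-1/4}/4>e^{-4}$. $\square$

## 3. The first $N$ edges of a geodesic

### Geodesics as wall systems

Fix vertices $u,v$. Let $\eta=(v_0,\dots,v_N)$ be a self-avoiding path with $v_0=u$ and edges $e_1,\dots,e_N$. Let $\mathcal A_\eta$ be the event that $\gamma(u,v)$ begins with $\eta$.

Let $T^\eta$ be the passage time, possibly infinite, in the graph with the edges of $\eta$ removed. Put $\tau_l=T^\eta(v_l,v)$.

When $\tau_N<\infty$, we define the wall on $J=\{i+1,\dots,j\}$ to be the condition
$$\sum_{l\in J}t_{e_l}\ \le\ \min\Big\{\min_{l\le i,\ l'\ge j}T^\eta(v_l,v_{l'}),\ \ \min_{l\le i}\,(\tau_l-\tau_N)\Big\}.\tag{8}$$
The right side depends only on the weights off $\eta$.

**Lemma 7.** *Almost surely, the following hold for every $\eta$.*

*(a) If $\tau_N<\infty$ and all walls inside $\{1,\dots,i\}$ hold, then $(v_0,\dots,v_i)=\gamma(u,v_i)$.*

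*(b) If $\tau_N<\infty$ and all walls inside $\{j+1,\dots,N\}$ hold, then $(v_j,\dots,v_N)$ is an initial segment of $\gamma(v_j,v)$.*

*(c) The event $\mathcal A_\eta$ occurs if and only if $\tau_N<\infty$ and all walls hold. In that case $T(u,v)=t(\eta)+\tau_N$.*

*Proof.* Put $X_l=t_{e_1}+\dots+t_{e_l}$. Any path between vertices of $\eta$ splits into pieces of two kinds: edges of $\eta$, and excursions that join two vertices of $\eta$ without using its edges.

(a) Let $\psi(l)=X_{\min(l,i)}$. A piece with endpoints $v_l,v_{l'}$, where $l<l'$, has weight at least $\psi(l')-\psi(l)$. This is clear for edges of $\eta$, and when $l\ge i$. In the remaining case it follows from the wall $\{l+1,\dots,\min(l',i)\}$. Summing over the pieces gives $T(u,v_i)\ge X_i$.

(b) We may assume $j<N$. Let $\psi(l)=X_{\max(l,j)}$. As in (a), each piece has weight at least the increment of $\psi$, now by the wall $\{\max(l,j)+1,\dots,l'\}$. So any path from $v_j$ to $v_l$ has weight at least $\psi(l)-X_j$.

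Take a path from $v_j$ to $v$, and let $v_l$ be its last vertex on $\eta$. The part after $v_l$ has weight at least $\tau_l$, and
$$\tau_l\ge\tau_N+X_N-\psi(l).$$
This is trivial for $l=N$, and otherwise follows from the wall $\{\max(l,j)+1,\dots,N\}$. Thus
$$T(v_j,v)\ge X_N-X_j+\tau_N\ge X_N-X_j+T(v_N,v).$$
So $(v_j,\dots,v_N)$ followed by $\gamma(v_N,v)$ is a walk of minimal weight. Since the weights are positive, it is the geodesic.

(c) Sufficiency is (b) with $j=0$. Conversely, suppose $\mathcal A_\eta$ occurs. The rest of the geodesic avoids the edges of $\eta$, so $\tau_N=T(v_N,v)$ and $T(u,v)=X_N+\tau_N$. Furthermore,
$$T^\eta(v_l,v_{l'})\ge X_{l'}-X_l,\qquad \tau_l\ge T(v_l,v)=X_N-X_l+\tau_N.$$
Since $X_l$ is increasing in $l$, these imply (8) for every $J$. $\square$

### The main estimate

For an integer $k\ge1$ set
$$n_k=\lceil k/\log_3\Delta\rceil,\qquad N_k=3^kn_k .$$
Then $n_k\le k$, $\ 3^k\le\Delta^{n_k}\le3^k\Delta$, and $N_{k+1}\le6N_k$.

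**Proposition 8.** *Let $N=N_k$. For each self-avoiding path $\eta$ from $u$ with $N$ edges, let $Y_\eta$ be a real random variable that depends only on the weights off $\eta$. Then for all $h\ge0$,*
$$\sum_\eta\mathbb P\big(\mathcal A_\eta,\ Y_\eta\le t(\eta)\le Y_\eta+h\big)\le C(1+h)N^{-\alpha}.$$

*Proof.* Write $n=n_k$ and take $q=1296(D+2)^2$. Then
$$e^{-\sqrt q/16}=e^{-9(D+2)/4}\le9^{-(D+2)}.$$
The events $\mathcal A_\eta$ are disjoint, so the sum is at most $1$. We may therefore assume that $k$ is so large that $n\ge4q$.

**Step 1: reduction to uniform weights.** Replace the weight density $\rho$ by its lower semicontinuous envelope. This changes it only on a null set. For $y>0$, the set $\{\rho>y\}$ is then open and of finite measure, so it is a union of bounded open intervals.

Independently for each edge, sample a point $(t_e,y_e)$ uniformly under the graph of $\rho$. Let $(a_e,a_e+\ell_e)$ be the component of $\{\rho>y_e\}$ containing $t_e$, and call it the *label* of $e$. Given all the labels, the variables $w_e=t_e-a_e$ are independent and uniform on $[0,\ell_e]$.

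Let $\mathcal P$ be the set of oriented self-avoiding paths with $n$ edges that start in $B(u,N)$. Since $N\le(2\Delta)^n$,
$$|\mathcal P|\le C_0N^D\Delta^n\le C_0(2\Delta)^{n(D+1)}.$$
Fix $\delta>0$ so small that $\varepsilon:=\mathbb P(\ell_e<\delta)$ satisfies $2\sqrt\varepsilon\le(2\Delta)^{-(D+2)}$. Let $\mathcal G$ be the event that every path in $\mathcal P$ has at least $n/2$ edges with $\ell_e\ge\delta$. Then
$$\mathbb P(\mathcal G^c)\le|\mathcal P|\,2^n\varepsilon^{n/2}\le C_0(2\Delta)^{-n}\le C_0/N.$$

It remains to bound the sum by $ChN^{-\alpha}$, conditionally on labels in $\mathcal G$. All probabilities and expectations below are conditional on such labels.

For $\sigma\in\mathcal P$, write $w(\sigma)=\sum_{e\in\sigma}w_e$. Then $\mathbb P(w(\sigma)\le\delta x)\le x^{n/2}$ for $0\le x\le1$. Since $n\ge4q$,
$$\mathbb E\,w(\sigma)^{-q}\le\delta^{-q}\,\frac{n/2}{n/2-q}\le2\delta^{-q}.\tag{9}$$

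**Step 2: iteration and counting.** Fix $\eta$ and the weights off $\eta$. If $\tau_N<\infty$, the conditions (8) form a wall system for $w_{e_1},\dots,w_{e_N}$. Let $K^\eta_I$ and $W_\eta(I)$ be the corresponding objects from Section 2. If $\tau_N=\infty$, take $K_I^\eta$ empty and $W_\eta(I)=0$.

Divide $[N]$ into $3^k$ consecutive blocks of length $n$. Applying Proposition 6 on $k$ successive levels gives
$$W_\eta([N])\le9^{-k(D+2)}\sum_{\text{blocks }I}W_\eta(I).\tag{10}$$

Fix a block $I=\{i+1,\dots,j\}$. On $K_I^\eta$, all walls disjoint from $I$ hold. By Lemma 7(a) and (b), the path $\eta$ is then determined by the weights and by its piece $\sigma=(v_i,\dots,v_j)\in\mathcal P$. In other words, almost surely, for each $\sigma\in\mathcal P$ there is at most one $\eta$ with this piece for which $K_I^\eta$ occurs. By Lemma 5 and (9),
$$\sum_\eta\mathbb EW_\eta(I)\le n^q\sum_{\sigma\in\mathcal P}\mathbb E\,w(\sigma)^{-q}\le2|\mathcal P|\,(n/\delta)^q.$$

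Now use $|\mathcal P|\le C_0N^D\Delta^n\le C_0\Delta\,n^D3^{k(D+1)}$, and sum over the $3^k$ blocks in (10). This gives
$$\sum_\eta\mathbb EW_\eta([N])\le C\,n^{D+q}\,3^{-k(D+2)}.$$
We have $(D+2)/q\ge1/(3888D)>\alpha$, while $n\le k$ and $N=3^kn$. Therefore
$$\Big(\sum_\eta\mathbb EW_\eta([N])\Big)^{1/q}\le CN^{-\alpha}.\tag{11}$$

**Step 3: Hölder's inequality.** Let $m_\eta$ be the probability of $\mathcal A_\eta$ given the weights off $\eta$. It vanishes if $\tau_N=\infty$. Otherwise, Lemma 7(c) gives $m_\eta=F_{[N]}(c([N]))$ in the wall system of $\eta$. On $\mathcal A_\eta$, the conditional density of $w(\eta)$ is
$$F_{[N]}'(x)\,\mathbf 1_{x\le c([N])}\le W_\eta([N])^{1/q}\,m_\eta^{1-1/q},$$
by the definition of $\Lambda$.

Both $Y_\eta$ and $t(\eta)-w(\eta)$ are fixed by the conditioning. So the sum in the proposition is at most
$$h\sum_\eta\mathbb E\big[W_\eta([N])^{1/q}m_\eta^{1-1/q}\big]\le h\Big(\sum_\eta\mathbb EW_\eta([N])\Big)^{1/q}\Big(\sum_\eta\mathbb Em_\eta\Big)^{1-1/q}.$$
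Finally, $\sum_\eta\mathbb Em_\eta=\sum_\eta\mathbb P(\mathcal A_\eta)\le1$, and (11) completes the proof. $\square$

## 4. Proofs of Theorems 1 and 2

Every $r\ge3$ satisfies $r/6\le N_k\le r$ for some $k$. Smaller $r$ are handled by increasing $C$. Below, we set $Y_\eta=0$ whenever its formula involves an infinite passage time.

*Proof of Theorem 1.* Choose $N=N_k$ as above for $r=\operatorname{dist}(u,v)$. The geodesic has at least $N$ edges, so exactly one $\mathcal A_\eta$ occurs. On this event $T(u,v)=t(\eta)+\tau_N$. Proposition 8 with $Y_\eta=a-\tau_N$ gives the first claim.

If $T(u,v)$ has finite standard deviation $\sigma$, Chebyshev's inequality places it in a fixed interval of length $4\sigma$ with probability at least $3/4$. So $C(1+4\sigma)r^{-\alpha}\ge3/4$, which gives the second claim. $\square$

*Proof of Theorem 2.* Choose $N=N_k\in[r/6,r]$. Suppose that $|\gamma(u,v)\setminus\gamma(u',v)|>r$ and $T(u,u')\le h$. Then $\mathcal A_\eta$ occurs for a path $\eta$ with $N$ edges, none of which is used by $\gamma(u',v)$. Hence $T(u',v)=T^\eta(u',v)$, and
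$$\big|t(\eta)+\tau_N-T^\eta(u',v)\big|=|T(u,v)-T(u',v)|\le h .$$
Apply Proposition 8 with $Y_\eta=T^\eta(u',v)-\tau_N-h$, and with $2h$ in place of $h$. $\square$

**Remark 9 (directed paths).** Theorem 1 also holds on $\mathbb Z^d$ when only steps in the positive coordinate directions are allowed and $v$ is reachable from $u$. The weights may then be real-valued, so a change of sign gives last-passage percolation.

To see this, take all paths to be directed. In (8), replace the right side by $T^\eta(v_i,v_j)$ if $j<N$, and by $\min\{T^\eta(v_i,v_N),\,\tau_i-\tau_N\}$ if $j=N$. A directed path meets the vertices of $\eta$ in increasing order. Thus a path from $u$ to $v_i$ meets $\eta$ only in $v_0,\dots,v_i$, and a path from $v_j$ meets it only in $v_j,\dots,v_N$. Lemma 7 follows with $\psi(l)=X_l$, without using positivity of the weights. The rest of the proof is unchanged.

## 5. Proof of Theorem 3

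Part (a) follows from coalescence by averaging over translations, as in [DEP1]. We may assume that $r$ is a large integer. Put
$$L=\lceil r^{\alpha/2}\rceil,\qquad h=L^{3/2},\qquad\varepsilon=r^{-\alpha/4},\qquad Q=\{0,\dots,L-1\}^d.$$

Suppose that $x'-x\in Q\cup(-Q)$. Then $\mathbb ET(x,x')\le CL$. By Markov's inequality and Theorem 2, for every $v$,
$$\mathbb P\big(T(x,x')>h\big)\le C\varepsilon,\qquad\mathbb P\big(|\gamma(x,v)\setminus\gamma(x',v)|>r/2\big)\le C\varepsilon.\tag{12}$$

Let $R_x$ be the largest number of vertices on a self-avoiding path that starts in $x+Q$ and has weight at most $2h$. By (1), $\mathbb P(R_x>m)\le L^de^{2\lambda h-m}$ for integers $m\ge0$. Since $d\ge2$,
$$\mathbb ER_x\le Ch\le C\varepsilon L^d.\tag{13}$$

We also use the following observation.

> $(*)$ Any geodesic contains at most $R_x$ vertices $y\in x+Q$ with $T(x,y)\le h$.

Indeed, its segment between the first and the last such vertex has weight at most $2h$.

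**(a)** Let $y\in Q$. By translation invariance,
$$\mathbb P(z\in\gamma(u,v))=\mathbb P\big(z+y\in\gamma(u+y,v+y)\big).$$
The vertex $z+y$ is at distance at least $r$ from $u+y$ and from $v+y$. Use (12) first to move the endpoint $u+y$ to $u$, and then to move $v+y$ to $v$. This gives
$$\mathbb P(z\in\gamma(u,v))\le\mathbb P\big(z+y\in\gamma(u,v),\ T(z,z+y)\le h\big)+C\varepsilon.$$
Average over $y\in Q$. By $(*)$ and (13), the average is at most $L^{-d}\,\mathbb ER_z+C\varepsilon\le C\varepsilon$.

**(b)** Tile $\mathbb Z^d$ by the boxes $x+Q$ with $x\in L\mathbb Z^d$. Call a vertex $v$ in the tile $x+Q$ *good* if
$$T(x,v)\le h,\qquad|\gamma(v,0)\setminus\gamma(x,0)|\le r,\qquad|\gamma(x,0)\setminus\gamma(v,0)|\le r,$$
and *bad* otherwise. By (12), each vertex is bad with probability at most $C\varepsilon$.

For each $z\in\mathcal H\cap B(0,r)$, choose an infinite geodesic from $0$ through $z$. Pair $z$ with the $r$ vertices $v$ that come $j$ steps after it on this geodesic, for $r<j\le2r$. There are $r\,|\mathcal H\cap B(0,r)|$ pairs. In each of them $v\in B(0,3r)$, and $z$ lies $j$ steps along $\gamma(v,0)$. So each $v$ belongs to at most $r$ pairs.

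Now count the pairs $(z,v)$ in which $v$ is a good vertex of a fixed tile $x+Q$. In such a pair, $z$ lies on $\gamma(x,0)$ within $3r$ steps of $x$, which leaves at most $3r+1$ choices of $z$. For each $z$, the observation $(*)$ leaves at most $R_x$ choices of $v$. Hence
$$r\,|\mathcal H\cap B(0,r)|\le r\,\big|\{v\in B(0,3r):v\text{ is bad}\}\big|+(3r+1)\sum_xR_x,$$
where the sum runs over the tiles that meet $B(0,3r)$. There are at most $C(r/L)^d$ such tiles. Taking expectations and using (13) gives $\mathbb E|\mathcal H\cap B(0,r)|\le C\varepsilon r^d$. $\square$

## References

[A] K. S. Alexander, *Geodesics, bigeodesics, and coalescence in first passage percolation in general dimension*, arXiv:2001.08736.

[AB] S. Armstrong, A. Bou-Rabee, *Fluctuation bounds for rotationally invariant first-passage percolation*, arXiv:2610.42124.

[ADH] A. Auffinger, M. Damron, J. Hanson, *50 Years of First-Passage Percolation*, AMS University Lecture Series 68, 2017.

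[AH] D. Ahlberg, C. Hoffman, *Random coalescing geodesics in first-passage percolation*, arXiv:1609.02447.

[AHH] D. Ahlberg, J. Hanson, C. Hoffman, *The number of geodesics in planar first-passage percolation grows sublinearly*, arXiv:2208.11576.

[BC] E. Bates, S. Chatterjee, *Fluctuation lower bounds in planar random growth models*, arXiv:1810.03656.

[BKS] I. Benjamini, G. Kalai, O. Schramm, *First passage percolation has sublinear distance variance*, Ann. Probab. 31 (2003).

[BSS] R. Basu, V. Sidoravicius, A. Sly, *Rotationally invariant first passage percolation: Breaking the $n/\log n$ variance barrier*, arXiv:2604.01214.

[C] S. Chatterjee, *A general method for lower bounds on fluctuations of random variables*, arXiv:1706.04290.

[DEP1] B. Dembin, D. Elboim, R. Peled, *Coalescence of geodesics and the BKS midpoint problem in planar first-passage percolation*, arXiv:2204.02332.

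[DEP2] B. Dembin, D. Elboim, R. Peled, *On the influence of edges in first-passage percolation on $\mathbb Z^d$*, arXiv:2307.01162.

[DH] M. Damron, J. Hanson, *Bigeodesics in first-passage percolation*, Comm. Math. Phys. 349 (2017).

[DHHX] M. Damron, J. Hanson, C. Houdré, C. Xu, *Lower bounds for fluctuations in first-passage percolation for general distributions*, Ann. Inst. H. Poincaré Probab. Statist. 56 (2020).

[E] D. Elboim, *Small ball probabilities for the passage time in planar first-passage percolation*, arXiv:2406.10971.

[HW] J. M. Hammersley, D. J. A. Welsh, *First-passage percolation, subadditive processes, stochastic networks, and generalized renewal theory*, in Bernoulli–Bayes–Laplace Anniversary Volume, Springer, 1965.

[K] H. Kesten, *On the speed of convergence in first-passage percolation*, Ann. Appl. Probab. 3 (1993).

[KR] S. Karlin, Y. Rinott, *Classes of orderings of measures and related correlation inequalities. I*, J. Multivariate Anal. 10 (1980).

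[LW] T. LaGatta, J. Wehr, *Geodesics of random Riemannian metrics*, arXiv:1206.4939.

[N] S. Nakajima, *Divergence of shape fluctuation for general distributions in first-passage percolation*, Ann. Inst. H. Poincaré Probab. Statist. 56 (2020).

[NP] C. M. Newman, M. S. T. Piza, *Divergence of shape fluctuations in two dimensions*, Ann. Probab. 23 (1995).

[O] OpenAI, *No bigeodesics in planar first-passage percolation*, preprint, 2026, github.com/openai/math.

[P] C. J. Preston, *A generalization of the FKG inequalities*, Comm. Math. Phys. 36 (1974).

[PP] R. Pemantle, Y. Peres, *Planar first-passage percolation times are not tight*, in Probability and Phase Transition, Kluwer, 1994.

[WA] J. Wehr, M. Aizenman, *Fluctuations of extensive functions of quenched random couplings*, J. Stat. Phys. 60 (1990).

[Z] Y. Zhang, *Shape fluctuations are different in different directions*, Ann. Probab. 36 (2008).
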